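\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\UW}{\mathrm{UW}}
\newcommand{\dmc}{\dim_{\mathrm{mc}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Bottom spectrum and scalar curvature]{Bottom spectrum of manifolds with scalar curvature lower bound in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cheng's sharp upper bound for the bottom spectrum is shown to hold under a scalar curvature lower bound in every dimension $n\geq 3$, for manifolds that are large in the sense of macroscopic dimension. For $n\geq 5$ the only assumption is that the macroscopic dimension is at least $n-1$, and this cannot be weakened. The estimate applies to all uniformly contractible manifolds, and among universal covers of closed aspherical manifolds equality characterizes hyperbolic space. The proof reduces the sharp estimate to a recent, non-sharp, Urysohn width theorem.
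\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a complete connected Riemannian manifold without boundary. Its bottom spectrum is
\begin{equation*}
\lambda_1(M)=\inf_{0\neq\varphi\in C_c^\infty(M)}\frac{\int_M|\nabla\varphi|^2}{\int_M\varphi^2}.
\end{equation*}
Cheng \cite{C} proved that $\Ric\geq-(n-1)K$, where $K\geq0$, implies
\begin{equation}
\lambda_1(M)\leq\frac{(n-1)^2}{4}\,K, \label{cheng}
\end{equation}
with equality for hyperbolic space.

Munteanu and Wang \cite{MW1} showed that for $n=3$ the estimate (\ref{cheng}) follows from the scalar curvature bound $S\geq-6K$. They assumed that the Ricci curvature is bounded below, and that either $H_2(M,\mathbb Z)$ has no spherical classes, or $M$ has finitely many ends and finite first Betti number. In \cite{MW2} they removed the Ricci bound in the second case. In higher dimensions the known sharp results rely on the Dirac operator; see Davaux \cite{D}, J.~Wang and B.~Zhu \cite{WZ1}, and Liu \cite{L}. For instance, \cite{WZ1} treats spin universal covers of closed rationally essential manifolds whose fundamental group satisfies the strong Novikov conjecture.

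We prove (\ref{cheng}) in all dimensions under an assumption on the size of $M$ alone. The Urysohn width $\UW_k(M)$ is the infimum of those $D$ for which $M$ has a continuous map to a $k$-dimensional simplicial complex with all fibers of diameter at most $D$. Gromov's macroscopic dimension $\dmc M\leq n$ is the least $k$ with $\UW_k(M)<\infty$; see \cite{G1}.

\begin{theorem}\label{A1}
Let $(M^n,g)$ be complete with scalar curvature $S\geq-n(n-1)K$ for a constant $K\geq0$. Then
\begin{equation*}
\lambda_1(M)\leq\frac{(n-1)^2}{4}\,K
\end{equation*}
in each of the following cases.\newline
(I) $n\geq5$ and $\dmc M\geq n-1$.\newline
(II) $n\in\{3,4\}$ and $\dmc M=n$.\newline
(III) $n\in\{3,4\}$, $\dmc M=n-1$, and the Ricci curvature is bounded below.
\end{theorem}

Hyperbolic space shows that the constant is sharp. The following examples, both from \cite{MW1}, show that the threshold $n-1$ is sharp as well.

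\begin{example}\label{E1}
For $n\geq4$ and small $r$, the product $\mathbb H^{n-2}\times\mathbb S^2(r)$ has $S>0$, $\lambda_1>0$ and macroscopic dimension $n-2$. For $n=3$ the same holds for the universal cover of $(\mathbb S^2\times\mathbb S^1)\#(\mathbb S^2\times\mathbb S^1)$, with the lift of a metric of positive scalar curvature.
\end{example}

We do not know whether the Ricci bound in (III) can be dropped. This is the only case in which Theorem \ref{A1} falls short of the statement that $\dmc M\geq n-1$ always suffices.

Recall that $M$ is uniformly contractible if for every $r$ there is $R$ such that each ball of radius $r$ is contractible in the concentric ball of radius $R$.

\begin{corollary}\label{A2}
The estimate (\ref{cheng}) holds for every complete uniformly contractible manifold of dimension $n\geq3$ with $S\geq-n(n-1)K$. In particular, it holds for the universal cover of every closed aspherical manifold with this scalar curvature bound.
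\end{corollary}

No bounded geometry and no form of the Novikov conjecture is assumed here. For universal covers we also settle the case of equality.

\begin{theorem}\label{A3}
Let $N$ be a closed manifold of dimension $n\geq3$ with $S\geq-n(n-1)$, whose universal cover $M$ has $\dmc M\geq n-1$. If $\lambda_1(M)=\frac{(n-1)^2}{4}$, then $M$ is isometric to $\mathbb H^n$.
\end{theorem}

Under $\Ric\geq-(n-1)$ this rigidity is due to X.~Wang \cite{W}, and our proof ends by applying his theorem. Under the spin and Novikov assumptions above it is due to Wang and Zhu \cite{WZ2}; see also Bei and Cecchini \cite{BC}.

In dimension three the estimate also holds for many manifolds of macroscopic dimension one. A short addition to the argument of \cite{MW2} removes the Ricci bound from the first case of \cite{MW1} and allows infinitely many ends in the second.

\begin{theorem}\label{A4}
Let $(M^3,g)$ be complete with $S\geq-6K$, where $K\geq0$. Then $\lambda_1(M)\leq K$ in each of the following cases.\newline
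(A) $M$ is orientable and every embedded two-sphere is zero in $H_2(M,\mathbb Z)$.\newline
(B) $M$ has at most countably many ends and $b_1(M)<\infty$.
\end{theorem}

Theorems \ref{A1} and \ref{A3} depend on the following result, proved in \cite{O2} for $m\geq4$, on the basis of \cite{O1}, and in \cite{O3} for $m=3$. These are recent preprints, and we use the result as stated there without reproving it. Theorem \ref{A4} does not use it. Inequalities between operators are meant in the sense of quadratic forms on $C_c^\infty$.

\begin{theorem}[OpenAI]\label{OA}
For each $m\geq3$ there is a constant $C_m$ such that every complete connected $m$-manifold with $-4\Delta+S\geq c>0$ has a continuous map to a simplicial complex of dimension at most $m-2$ whose fibers have diameter at most $C_m/\sqrt c$.
\end{theorem}

Applied directly, Theorem \ref{OA} gives only $\lambda_1(M)\leq\frac{n(n-1)}{4}K$. The sharp bound requires replacing the coefficient $4$ by
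\begin{equation*}
\gamma=\frac{4n}{n-1},
\end{equation*}
which is the largest coefficient that hyperbolic space permits.

Let us describe how this is done. If $u$ is a positive ground state, a conformal change by a power of $u$ lowers the coefficient from nearly $\gamma$ to $4$. The conformal factor is unbounded, however, so all control of distances is lost. A bounded factor can be used only where $-\ln u$ is close to a chosen level $\tau$, and without a Ricci bound this region may be arbitrarily thin. We therefore make $\tau$ an extra coordinate. On $M\times\R$, the loss of positivity away from $\{\tau=-\ln u\}$ is compensated by a prescribed mean curvature function, as in Gromov's $\mu$-bubble method \cite{G2}. In place of a $\mu$-bubble, which could be singular, we use a smooth graph over an open subset of $M\times\R$ separating the two ends of the lines $\{x\}\times\R$. Theorem \ref{OA} is applied to this $(n+1)$-dimensional graph. The Freudenthal suspension theorem then carries the width bound back to $M$. This last step is the source of the condition $n\geq5$.

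The use of graphs goes back to the work of Schoen and Yau \cite{SY} on Jang's equation. Weighted graphs are a main tool in \cite{O1,O2}. Z.~Wang and J.~Zhu \cite{ZZ} combine such a graph with a conformal change in their study of quadratic decay of scalar curvature, and our proof of case (III) is close to theirs in method.

Section \ref{Gr} contains the facts about graphs that we need. Theorem \ref{A1} and Corollary \ref{A2} are proved in Section \ref{Est}, Theorem \ref{A3} in Section \ref{Max}, and Theorem \ref{A4} in Section \ref{Three}.

\section{Graphs with prescribed mean curvature}\label{Gr}

For a Riemannian manifold $(X^m,G)$ and a smooth function $\psi$, set
\begin{equation*}
S_\psi(G)=S+2\Delta\psi-|\nabla\psi|^2 .
\end{equation*}
Integration by parts gives $\int(2\Delta\psi-|\nabla\psi|^2)\varphi^2\leq4\int|\nabla\varphi|^2$. Hence $S_\psi(G)\geq c$ implies $-4\Delta+S\geq c$. The usual formulas for a conformal change give
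\begin{equation}
e^{2\phi}\,S_{\chi+(m-1)\phi}(e^{2\phi}G)=S_\chi(G)-2\langle\nabla\chi,\nabla\phi\rangle-(m-1)|\nabla\phi|^2 . \label{conf}
\end{equation}

For a smooth function $t$, write
\begin{equation*}
W=\sqrt{1+|\nabla t|^2},\qquad w=\ln W,\qquad Z=\frac{\nabla t}{W},\qquad \mathcal Mt=\dv Z-Z(\psi).
\end{equation*}
The graph of $t$ in $X\times\R$ has induced metric $\hat G=G+dt^2$ and downward unit normal $(Z,-1/W)$. Its second fundamental form is $A=\nabla^2t/W$ and its mean curvature is $H=\dv Z$. Hatted operators, their inner products, and $|A|$ refer to $\hat G$. The next lemma is a weighted form of the Schoen--Yau identity; compare \cite{O2,ZZ}.

\begin{lemma}\label{id}
With $P=\mathcal Mt$ we have
\begin{equation}
\hat\Delta w-|\hat\nabla w|^2-\langle\hat\nabla w,\hat\nabla\psi\rangle=|A|^2+\Ric(Z,Z)+\nabla^2\psi(Z,Z)+Z(P) \label{jac}
\end{equation}
and
\begin{equation}
S_{\psi+w}(\hat G)=S_\psi(G)+P^2+|A|^2+|\hat\nabla w|^2+2Z(P). \label{sy}
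\end{equation}
\end{lemma}

\begin{proof}
Since the vertical direction is parallel and $\hat\nabla t=Z/W$, the function $1/W=e^{-w}$ satisfies the Jacobi equation
\begin{equation*}
\hat\Delta e^{-w}+\left(|A|^2+\Ric(Z,Z)+Z(H)\right)e^{-w}=0 .
\end{equation*}
Differentiating $W$ gives $dw=A(Z,\cdot)$ and $\nabla_ZZ=\nabla w-Z(w)Z=\hat\nabla w$. As $H=P+Z(\psi)$, it follows that
\begin{equation*}
Z(H)=Z(P)+\nabla^2\psi(Z,Z)+\langle\hat\nabla w,\hat\nabla\psi\rangle .
\end{equation*}
This proves (\ref{jac}). To obtain (\ref{sy}), substitute (\ref{jac}) and
\begin{gather*}
\hat S=S-2\Ric(Z,Z)+H^2-|A|^2,\\
\hat\Delta\psi=\Delta\psi-\nabla^2\psi(Z,Z)-HZ(\psi),\qquad|\hat\nabla\psi|^2=|\nabla\psi|^2-Z(\psi)^2
\end{gather*}
into the definition of $S_{\psi+w}(\hat G)$.
\end{proof}

If $P(x)=p(x,t(x))$ for a function $p(x,z)$ on $X\times\R$, then
\begin{equation}
Z(P)=\langle Z,\nabla_xp\rangle+p_z\left(W-W^{-1}\right). \label{zp}
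\end{equation}
We now solve this equation, allowing the solution to take infinite values. The gradient estimate is of Korevaar's type \cite{K}, and the approximation by closed manifolds follows \cite{O2}.

\begin{lemma}\label{ex}
Let $(X,G)$ be complete, and let $\psi$ and $p$ be smooth with $p_z>0$. There is a continuous function $t:X\to[-\infty,\infty]$ with the following properties.\newline
(i) On $U=\{|t|<\infty\}$, the function $t$ is smooth and $\mathcal Mt=p(x,t)$. The metric $\hat G$ is complete on each component of $U$.\newline
(ii) Let $B$ be the unit ball about a point $x_0$. There is a constant $\Theta$, depending only on $m$, on a lower Ricci bound on $B$ and on $\sup_B|\nabla\psi|$, such that for all $z\in\R$,
\begin{equation*}
\inf_Bp(\cdot,z)>\Theta\ \Longrightarrow\ t(x_0)\leq z,\qquad\sup_Bp(\cdot,z)<-\Theta\ \Longrightarrow\ t(x_0)\geq z .
\end{equation*}
\end{lemma}

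\begin{proof}
We begin with an estimate for smooth solutions. Let $0\leq\zeta\leq1$ be smooth with compact support in $X\times\R$, and restrict it to the graph. On the support of $\zeta$ the mean curvature $H=p+Z(\psi)$ is bounded. Hence $|\hat\nabla\zeta|+|\hat\Delta\zeta|\leq C$, whatever the slope of the graph. At a positive maximum of $\zeta W$ we have $\hat\nabla w=-\hat\nabla\zeta/\zeta$ and $\hat\Delta w-|\hat\nabla w|^2\leq-\hat\Delta\zeta/\zeta$. So the left side of (\ref{jac}) is at most $C/\zeta$ there. By (\ref{zp}), the right side is at least $p_zW-C$. Therefore
\begin{equation}
\zeta W\leq C, \label{grad}
\end{equation}
where $C$ depends only on $\zeta$, $G$, $\psi$, and on a $C^1$ bound for $p$ and a positive lower bound for $p_z$ on the support of $\zeta$.

Exhaust $X$ by bounded domains $\Omega_j$, and choose compactly supported cut-off functions $\eta_j$ equal to one on $\Omega_j$. By doubling a larger domain, embed a neighborhood of the support of $\eta_j$ in a closed manifold, and extend $G$ and $\psi$ smoothly to it. On this closed manifold consider
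\begin{equation*}
\mathcal Mt=s\,\eta_j\,p(x,t)+t/j,\qquad0\leq s\leq1 .
\end{equation*}
For $s=0$ we have the solution $t=0$. The maximum principle gives $|t|\leq j\max|\eta_jp(\cdot,0)|$, and then (\ref{grad}) bounds $|\nabla t|$. The H\"older gradient estimate and the Schauder estimates \cite[Chapters 6 and 13]{GT} bound all higher derivatives. The linearization is invertible because its zeroth order coefficient is negative. The continuity method thus gives a smooth solution $t_j$ for $s=1$.

By (\ref{grad}), for each compact $C_0\subset X$ and each $T$, the gradient of $t_j$ is bounded on $C_0\cap\{|t_j|\leq T\}$ uniformly for large $j$. So the functions $\arctan t_j$ are locally equicontinuous. A subsequence converges locally uniformly to $\arctan t$, with $t:X\to[-\infty,\infty]$ continuous. On $U$ the same elliptic estimates give smooth convergence, so $\mathcal Mt=p(x,t)$ there. By continuity of $t$, its graph over $U$ is closed in the complete manifold $X\times\R$. This proves (i).

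For (ii), let $d$ be the distance to $x_0$ and let $\beta=(1-d^2)^{-1}$ on $B$. Then
\begin{equation*}
\mathcal M\beta=\vartheta'(d)+\vartheta(d)\left(\Delta d-\langle\nabla\psi,\nabla d\rangle\right),\qquad\vartheta(d)=\frac{2d}{\sqrt{(1-d^2)^4+4d^2}} .
\end{equation*}
The Laplacian comparison theorem gives $\mathcal M\beta\leq\Theta$, in the sense of upper support functions at cut points. Let $x_j\in B$ be a maximum point of $t_j-\beta$. Then $t_j(x_j)\geq t_j(x_0)$ and $\mathcal Mt_j(x_j)\leq\Theta$. If $t(x_0)>z$, then $t_j(x_j)>z$ for large $j$, and so $p(x_j,z)+z/j\leq\Theta$. Letting $j\to\infty$ gives $\inf_Bp(\cdot,z)\leq\Theta$. The second implication follows in the same way from the minimum of $t_j+\beta$.
\end{proof}

\section{Spectral estimate}\label{Est}

We first prove two topological lemmas. The first is standard, and is included because the maps in Theorem \ref{OA} are not asserted to be proper.

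\begin{lemma}\label{cover}
Suppose that a complete connected manifold $Y$ has a continuous map $F$ to a $k$-dimensional simplicial complex with fibers of diameter at most $D$. Then $Y$ has a locally finite open cover of multiplicity at most $k+1$ by sets of diameter at most $D+1$.
\end{lemma}

\begin{proof}
Let $Y'$ be obtained by collapsing each component of each fiber to a point. The fibers are compact. So each component has arbitrarily small bounded open neighborhoods $O$ whose boundary misses that fiber, and $O\setminus F^{-1}(F(\partial O))$ is then a saturated neighborhood. It follows that $Y\to Y'$ is closed with compact fibers, and that $Y'$ is metrizable and $\sigma$-compact. The map induced by $F$ on $Y'$ has totally disconnected fibers. By Hurewicz's theorem on dimension-lowering maps and the countable sum theorem \cite{E}, $\dim Y'\leq k$. Now cover $Y'$ by open sets whose preimages have diameter at most $D+1$, pass to a locally finite refinement of multiplicity at most $k+1$, and pull it back to $Y$.
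\end{proof}

The second lemma transfers a width bound to $M$ from a set that separates $M\times\R$.

\begin{lemma}\label{susp}
Let $M^n$ be complete, and let $k\geq2$ satisfy $n\leq2k-1$. Let $\rho:M\times\R\to[0,1]$ be continuous. Assume that, over each compact subset of $M$, we have $\rho(x,\tau)=0$ for $\tau$ sufficiently negative and $\rho(x,\tau)=1$ for $\tau$ sufficiently positive. Assume also that $\{0<\rho<1\}$ carries a locally finite partition of unity $\{\rho_i\}$ such that at most $k+1$ of the $\rho_i$ are positive at any point, and each set $\{\rho_i>0\}$ projects to a set of diameter at most $D$ in $M$. Then $\UW_k(M)\leq2D+4$.
\end{lemma}

\begin{proof}
Triangulate $M$ by simplices of diameter at most one. For a simplex $\sigma$, consider the finitely many vertices of the triangulation within distance $D+1$ of $\sigma$. Let $E_\sigma$ be the $k$-skeleton of the abstract simplex that they span. Then $E_\sigma$ is $(k-1)$-connected, and $E_{\sigma'}\subset E_\sigma$ when $\sigma'$ is a face of $\sigma$.

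It suffices to find a continuous map $\Phi:M\to\bigcup_\sigma E_\sigma$ with $\Phi(\sigma)\subset E_\sigma$ for all $\sigma$. Indeed, if $\Phi(x)=\Phi(y)$, then any vertex in the support of $\Phi(x)$ is within distance $D+2$ of both $x$ and $y$.

Write points of the unreduced suspension of $E_\sigma$ as $[e,r]$, with $e\in E_\sigma$ and $0\leq r\leq1$. Let $\Omega_\sigma$ be the space of paths in the suspension from the pole $r=0$ to the pole $r=1$. We embed $E_\sigma$ in $\Omega_\sigma$ by sending $e$ to the path $r\mapsto[e,r]$. By the Freudenthal theorem \cite[Corollary 4.24]{H}, this embedding induces an isomorphism on $\pi_i$ for $i<2k-1$ and a surjection for $i=2k-1$. Thus the pair $(\Omega_\sigma,E_\sigma)$ is $n$-connected.

For each $i$, choose a vertex $v_i$ within distance one of the projection of $\{\rho_i>0\}$. For $x\in M$ define the path
\begin{equation*}
\Gamma(x):\ \tau\mapsto\Big[\sum_i\rho_i(x,\tau)\,v_i,\ \rho(x,\tau)\Big],\qquad\tau\in[-\infty,\infty]\cong[0,1],
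\end{equation*}
understood to be at a pole when $\rho$ is $0$ or $1$. Then $\Gamma$ maps each $\sigma$ continuously into $\Omega_\sigma$.

We deform $\Gamma$ by induction over the skeleta of $M$, keeping each $\sigma$ inside $\Omega_\sigma$ and ending inside $E_\sigma$. Suppose that the homotopy has been defined on $\partial\sigma\times[0,1]$. Together with $\Gamma|_\sigma$, it defines a disk in $\Omega_\sigma$ of dimension at most $n$ with boundary in $E_\sigma$. Since $(\Omega_\sigma,E_\sigma)$ is $n$-connected, the homotopy extends to $\sigma\times[0,1]$ so that $\sigma\times\{1\}$ maps into $E_\sigma$. The final map is $\Phi$.
\end{proof}

The next lemma is where the coefficient $\gamma=\frac{4n}{n-1}$ enters.

\begin{lemma}\label{prod}
Let $(M^n,g)$ be complete, $n\geq3$, with $S\geq-\Lambda$ and $-2b_0\Delta+S\geq1$, where $\Lambda\geq0$ and $1\leq b_0<\gamma/2$. Then $X=M\times\R$ carries a complete metric $G$ and smooth functions $\psi$ and $h$ such that
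\begin{equation}
S_\psi(G)+\Big(1-\frac\kappa4\Big)h^2-2|\nabla h|\geq2c, \label{pos}
\end{equation}
where $\kappa\in(0,1)$ and $c>0$ depend only on $n$, $b_0$ and $\Lambda$. The projection $(X,G)\to(M,g)$ is $1$-Lipschitz. Over each compact subset of $M$, the Ricci curvature of $G$ and $|\nabla\psi|$ are bounded, and $h\to\mp\infty$ uniformly as $\tau\to\pm\infty$.
\end{lemma}

\begin{proof}
There is a smooth $u>0$ with $-2b_0\Delta u+Su\geq u$. This follows from \cite{FS} if $M$ is noncompact; otherwise take the first eigenfunction. With $f=-\ln u$ and $q=|\nabla f|$,
\begin{equation}
\Delta f\geq q^2+\frac{1-S}{2b_0}. \label{f}
\end{equation}
The polynomial
\begin{equation*}
Q(a,b)=2b-b^2+2ab-na^2
\end{equation*}
is concave, and $Q(0,1)=1$. Moreover, $Q(b_0/n,b_0)=b_0\left(2-\frac{n-1}{n}b_0\right)$ is positive, precisely because $b_0<\gamma/2$. Define positive constants $\kappa$, $\delta$ and $L$ by
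\begin{equation*}
3\kappa=\min\{1,Q(b_0/n,b_0)\},\qquad\delta^2=\frac\kappa2,\qquad\frac\kappa4\,\delta^2L^2=1+\Lambda .
\end{equation*}
Let $0\leq\zeta(s)\leq1$ be a smooth compactly supported function on $\R$, equal to one on $[-L,L]$. Set
\begin{equation*}
(a(s),b(s))=(1-\zeta(s))\,(0,1)+\zeta(s)\,(b_0/n,b_0).
\end{equation*}
We choose $\zeta$ to vary so slowly that $2|b'|\leq\kappa$. Note that $0\leq a\leq1$, $1\leq b\leq b_0$, and $Q(a,b)\geq3\kappa$ by concavity. Let
\begin{equation*}
\phi(s)=\int_s^\infty a,\qquad\chi(s)=\int_0^sb .
\end{equation*}
Then $\phi$ is nonnegative and bounded. On $X$ put $s=f(x)-\tau$ and define
\begin{equation*}
G=e^{2\phi(s)}g+T^2d\tau^2,\qquad\psi=\chi(s)+(n-1)\phi(s),\qquad h=\delta\,s\,e^{-\phi(s)},
\end{equation*}
with $T\geq1$ to be chosen. Over a compact subset of $M$ and for large $|\tau|$, the metric $G$ is a product and $\psi-f+\tau$ is locally constant. So only (\ref{pos}) needs proof.

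Fix $\tau$ and consider the slice metric $g_\tau=e^{2\phi}g$. On it, $|\nabla h|_{g_\tau}=\delta|1+as|e^{-2\phi}q$. By (\ref{conf}) and (\ref{f}),
\begin{align*}
I&:=e^{2\phi}\left(S_\psi(g_\tau)+h^2-2|\nabla h|_{g_\tau}\right)\\
&\geq\frac b{b_0}+\Big(1-\frac b{b_0}\Big)S+\left(Q(a,b)+a^2+2b'\right)q^2+\delta^2s^2-2\delta q-2\delta a|s|q .
\end{align*}
We estimate the last two terms by $2\delta q\leq\kappa q^2+\frac12$ and
\begin{equation*}
2\delta a|s|q\leq(a^2+\kappa)q^2+\frac{a^2}{a^2+\kappa}\,\delta^2s^2\leq(a^2+\kappa)q^2+\Big(1-\frac\kappa2\Big)\delta^2s^2 .
\end{equation*}
The resulting coefficient of $q^2$ is nonnegative. Hence
\begin{equation*}
I\geq\frac b{b_0}-\Big(1-\frac b{b_0}\Big)\Lambda-\frac12+\frac\kappa2\,\delta^2s^2\geq\frac12+\frac\kappa4\,\delta^2s^2 .
\end{equation*}
For the last inequality we used $b=b_0$ when $|s|\leq L$, and the choice of $L$ when $|s|\geq L$.

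Finally, in the coordinate $r=T\tau$,
\begin{equation*}
S_\psi(G)=S_\psi(g_\tau)-2n\phi_{rr}-n(n+1)\phi_r^2+2\psi_{rr}+2n\phi_r\psi_r-\psi_r^2,
\end{equation*}
and $|\nabla h|_G\leq|\nabla h|_{g_\tau}+|h_r|$. The first two $s$-derivatives of $\phi$ and $\psi$, and the first $s$-derivative of $h$, are bounded in terms of $n$, $b_0$ and $\Lambda$. So the left side of (\ref{pos}) is at least $\frac12e^{-2\sup\phi}-C/T$. Taking $T$ large proves (\ref{pos}) with $c=\frac18e^{-2\sup\phi}$.
\end{proof}

We can now prove the width estimate behind cases (I) and (II).

\begin{theorem}\label{width}
Let $(M^n,g)$ be complete, $n\geq3$, with $S\geq-\Lambda$ and $-\gamma\Delta+S\geq\varepsilon$, where $\Lambda\geq0$ and $\varepsilon>0$. Let $k=n-2$ if $n\geq5$, and $k=n-1$ if $n\in\{3,4\}$. Then
\begin{equation*}
\UW_k(M)\leq C(n,\Lambda,\varepsilon).
\end{equation*}
\end{theorem}

\begin{proof}
For $0<\theta<1$ we have $-\theta\gamma\Delta+S\geq\theta\varepsilon-(1-\theta)\Lambda$. Take $\theta$ so close to one that the right side is at least $\varepsilon/2$ and $b_0=\theta\gamma/2\geq1$. After rescaling $g$, Lemma \ref{prod} applies. Let $X$, $G$, $\psi$, $h$, $\kappa$ and $c$ be as given there, and put
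\begin{equation*}
p(\cdot,z)=h+\eta\arctan z,\qquad\eta=\frac{\sqrt{\kappa c}}{\pi} .
\end{equation*}
Then $p_z>0$ and $p^2\geq(1-\frac\kappa4)h^2-c$. Let $t$ and $U$ be given by Lemma \ref{ex}. By (\ref{sy}), (\ref{zp}) and (\ref{pos}),
\begin{equation*}
S_{\psi+w}(\hat G)\geq S_\psi(G)+p^2-2|\nabla h|\geq c\quad\text{on }U .
\end{equation*}
The function $p-h$ is bounded. So Lemma \ref{ex}(ii) shows that, over each compact subset of $M$, we have $t=-\infty$ for $\tau$ sufficiently negative and $t=+\infty$ for $\tau$ sufficiently positive.

Apply Theorem \ref{OA}, with $m=n+1$, and Lemma \ref{cover} to each component of $(U,\hat G)$. This gives a locally finite open cover $\{O_i\}$ of $U$ of multiplicity at most $n$. Each $O_i$ lies in one component and has $\hat G$-diameter at most $D=C_{n+1}/\sqrt c+1$. Both $t$ and the projection to $M$ are $1$-Lipschitz for $\hat G$.

Call $i$ positive if $t>0$ somewhere on $O_i$. Take a partition of unity $\{\mu_i\}$ subordinate to the cover, and set
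\begin{equation*}
\rho=\sum_{i\text{ positive}}\mu_i .
\end{equation*}
Then $\rho=1$ where $t>0$, and $\rho=0$ where $t\leq-D$. Since $t$ is continuous on $X$, the function $\rho$ extends continuously to $X$, by $1$ on $\{t=+\infty\}$ and by $0$ on $\{t=-\infty\}$.

A point with $0<\rho<1$ lies in some $O_i$ with $i$ not positive. It therefore lies in at most $n-1\leq k+1$ of the sets with $i$ positive. The functions $\rho_i=\mu_i/\rho$, for $i$ positive, thus satisfy the hypotheses of Lemma \ref{susp}. Since $n\leq2k-1$, we conclude that $\UW_k(M)\leq2D+4$.
\end{proof}

When a gradient estimate is available, a graph over $M$ itself suffices, and the restriction on the dimension disappears.

\begin{theorem}\label{lip}
Let $(M^n,g)$ be complete, $n\geq3$, with Ricci curvature bounded below. Suppose that there is a smooth $u>0$ with $|\nabla\ln u|$ bounded and $-\gamma\Delta u+Su\geq\varepsilon u$ for some $\varepsilon>0$. Then $\UW_{n-2}(M)<\infty$.
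\end{theorem}

\begin{proof}
Let $f=-\ln u$, $q=|\nabla f|$, $a=\frac2{n-1}$ and $\psi=naf$. Since $2na=\gamma$,
\begin{equation*}
S_\psi(g)\geq\varepsilon+(2na-n^2a^2)q^2=\varepsilon-na^2q^2 .
\end{equation*}
Apply Lemma \ref{ex} on $M$ with $p(x,z)=\delta\,(z/T-f(x))$, where $\delta,T>0$ will be chosen below. The constant $\Theta$ can be taken independent of $x_0$, so part (ii) gives
\begin{equation*}
|t/T-f|\leq\frac{\Theta+1}{\delta}+\sup q .
\end{equation*}
Thus $U=M$, and $\phi=a(t/T-f)$ is bounded.

Let $\bar g=e^{2\phi}\hat g$ and $\bar\psi=\psi+w+(n-1)\phi$. Write $y=Z(f)$ and $\xi=\hat\nabla f$, so that $q^2=y^2+|\xi|^2$. Also write $\theta=\hat\nabla t/T$, so that $|\theta|\leq1/T$. By (\ref{conf}), (\ref{sy}) and (\ref{zp}),
\begin{equation}
\begin{split}
e^{2\phi}S_{\bar\psi}(\bar g)\geq{}&\varepsilon-2\delta q-na^2q^2+J\\
&-2a\langle\hat\nabla w,\theta\rangle-2a^2\langle\xi,\theta\rangle-(n-1)a^2|\theta|^2,
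\end{split}\label{l1}
\end{equation}
where
\begin{equation*}
J=P^2+|A|^2+|\hat\nabla w|^2+2a\langle\hat\nabla w,\xi\rangle+(n+1)a^2|\xi|^2 .
\end{equation*}

At a point where $\nabla t\neq0$, let $e$ be the $\hat g$-unit vector in the direction of $Z$, and let $\alpha=A(e,e)$. Since $Z=|\nabla t|\,e$ and $dw=A(Z,\cdot)$, we have $e(w)e(f)=\alpha y$. As $H=P+nay$,
\begin{equation*}
P^2+|A|^2\geq P^2+\frac{(P+nay-\alpha)^2}{n-1}\geq\frac{(nay-\alpha)^2}{n}\geq na^2y^2-2a\,e(w)e(f).
\end{equation*}
If $\xi'$ is the component of $\xi$ orthogonal to $e$, it follows that
\begin{equation*}
J\geq na^2q^2+|\hat\nabla w+a\xi'|^2 .
\end{equation*}
Because $\theta$ is parallel to $e$, we have $\langle\hat\nabla w,\theta\rangle=\langle\hat\nabla w+a\xi',\theta\rangle$. So (\ref{l1}) yields
\begin{equation*}
e^{2\phi}S_{\bar\psi}(\bar g)\geq\varepsilon-2\delta q-\frac{2a^2q}{T}-\frac{na^2}{T^2}.
\end{equation*}
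Where $\nabla t=0$ this inequality is immediate from (\ref{l1}), as $y$, $\theta$ and $\hat\nabla w$ vanish there.

For small $\delta$ and large $T$ the right side is at least $\varepsilon/2$. Since $\phi$ is bounded, $S_{\bar\psi}(\bar g)$ has a positive lower bound, and $\bar g$ dominates a positive multiple of $g$. Theorem \ref{OA}, applied to $\bar g$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A1}]
Suppose that (\ref{cheng}) fails. Then $\varepsilon=\gamma\lambda_1(M)-n(n-1)K$ is positive and $-\gamma\Delta+S\geq\varepsilon$. In cases (I) and (II) this contradicts Theorem \ref{width}. In case (III), take $u>0$ with $\Delta u=-\lambda_1(M)u$. The Cheng--Yau gradient estimate \cite{CY} bounds $|\nabla\ln u|$, and Theorem \ref{lip} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{A2}]
The universal cover of a closed aspherical manifold is uniformly contractible. By Gromov \cite{G1}, a uniformly contractible manifold $M$ has $\dmc M=n$, so Theorem \ref{A1} applies. We recall the reason. If $\dmc M<n$, then Lemma \ref{cover} gives a proper map from $M$ to a locally finite nerve $\mathcal N$ of dimension less than $n$. Using uniform contractibility on successive skeleta, one builds a proper map $\mathcal N\to M$ such that the composition is at bounded distance from the identity, and hence properly homotopic to it. This is impossible, since $H^n_c(M;\mathbb Z_2)\neq0$ and $H^n_c(\mathcal N;\mathbb Z_2)=0$.
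\end{proof}

\section{Manifolds with maximal bottom spectrum}\label{Max}

The proof of Theorem \ref{A3} is variational. The estimate of Section \ref{Est} holds for metrics on $M$ that are not invariant under the deck group. We may therefore perturb $g$ in a direction built from the ground state.

\begin{proof}[Proof of Theorem \ref{A3}]
Let $\lambda=\frac{(n-1)^2}{4}$, so that $\gamma\lambda=n(n-1)$. Take $u>0$ on $M$ with $\Delta u=-\lambda u$. Put $f=-\ln u$ and $q=|\nabla f|$, so that
\begin{equation*}
\Delta f=\lambda+q^2 .
\end{equation*}
Since $N$ is closed, the Harnack and Schauder estimates show that all derivatives of $f$ of positive order are bounded. Hence the tensor
\begin{equation*}
\mathcal E=-\Ric-2\nabla^2f+(4-\gamma)\,df\otimes df+\Big(2\Delta f-4q^2+\frac{\gamma q^2+S}{2}\Big)g
\end{equation*}
is bounded, together with all its derivatives. For small $\varepsilon>0$ set $g_\varepsilon=g+\varepsilon\mathcal E$ and
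\begin{equation*}
F_\varepsilon(\varphi)=\int_M\left(\gamma|\nabla\varphi|^2_{g_\varepsilon}+S(g_\varepsilon)\varphi^2\right)dv_{g_\varepsilon}.
\end{equation*}

The metric $g_\varepsilon$ has bounded geometry and is bi-Lipschitz to $g$. If the operator $-\gamma\Delta+S$ of $g_\varepsilon$ had a positive lower bound, it would have a positive eigenfunction with positive eigenvalue \cite{FS}. This eigenfunction would have bounded logarithmic gradient, and Theorem \ref{lip} would give $\dmc M\leq n-2$. So there are $\varphi_\varepsilon\in C_c^\infty(M)$ with
\begin{equation*}
\int_M\varphi_\varepsilon^2\,dv_g=1,\qquad F_\varepsilon(\varphi_\varepsilon)\leq\varepsilon^2 .
\end{equation*}
These functions are bounded in $W^{1,2}$. Therefore
\begin{equation*}
F_\varepsilon(\varphi_\varepsilon)=F_0(\varphi_\varepsilon)+\varepsilon F'(\varphi_\varepsilon)+O(\varepsilon^2),
\end{equation*}
where the first variation is
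\begin{align*}
F'(\varphi)={}&\int_M\Big(-\gamma\,\mathcal E(\nabla\varphi,\nabla\varphi)+\frac{\tr\mathcal E}{2}\left(\gamma|\nabla\varphi|^2+S\varphi^2\right)\Big)\\
&+\int_M\left(\dv\dv\mathcal E-\Delta\tr\mathcal E-\langle\Ric,\mathcal E\rangle\right)\varphi^2 .
\end{align*}
On the other hand, integration by parts gives
\begin{equation}
F_0(\varphi)=\gamma\int_M|\nabla\varphi+\varphi\nabla f|^2+\int_M(S+\gamma\lambda)\varphi^2\geq0 . \label{gs}
\end{equation}
It follows that $F_0(\varphi_\varepsilon)\leq C\varepsilon$ and $F'(\varphi_\varepsilon)\leq C\varepsilon$.

For a bounded continuous function $\Phi$ on $M$, let $\E[\Phi]$ be the limit of $\int_M\Phi\,\varphi_\varepsilon^2$ along a fixed ultrafilter with $\varepsilon\to0$. Then $\E$ is a positive linear functional with $\E[1]=1$. For bounded tensor fields, write $\Phi\sim\Psi$ if $\E[|\Phi-\Psi|^2]=0$. By the Cauchy--Schwarz inequality, equivalent fields may be substituted for each other in algebraic expressions under $\E$.

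Both terms in (\ref{gs}) are nonnegative, so both tend to zero for $\varphi=\varphi_\varepsilon$. Hence $S\sim-\gamma\lambda$, and $\nabla\varphi_\varepsilon+\varphi_\varepsilon\nabla f\to0$ in $L^2$. The latter implies
\begin{equation}
\E[\dv Y]=2\,\E[\langle Y,\nabla f\rangle] \label{ibp}
\end{equation}
for every $C^1$-bounded vector field $Y$. Applying (\ref{ibp}) twice gives
\begin{align*}
\E[\dv\dv\mathcal E]&=\E[\langle\mathcal E,\,4\,df\otimes df-2\nabla^2f\rangle],\\
\E[\Delta\tr\mathcal E]&=\E[(4q^2-2\Delta f)\tr\mathcal E].
\end{align*}
By the definition of $\mathcal E$, the limit of $F'(\varphi_\varepsilon)$ is therefore $\E[|\mathcal E|^2]$. We conclude that $\mathcal E\sim0$.

Taking the trace and using $S\sim-\gamma\lambda$, we find
\begin{equation*}
0\sim\tr\mathcal E\sim\Big(\frac{(n-2)\gamma}{2}-2(n-1)\Big)(q^2-\lambda)=-\frac{2}{n-1}\,(q^2-\lambda).
\end{equation*}
Thus $q^2\sim\lambda$, and $\mathcal E\sim0$ becomes
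\begin{equation}
\Ric\sim-2\nabla^2f-\frac4{n-1}\,df\otimes df . \label{qe}
\end{equation}
For a $C^1$-bounded function $\eta$, formula (\ref{ibp}) with $Y=\eta\nabla f$ gives
\begin{equation}
\E[\langle\nabla\eta,\nabla f\rangle]=\E[\eta\,(q^2-\lambda)]=0 . \label{eta}
\end{equation}
The choice $\eta=q^2$ shows that $\E[\nabla^2f(\nabla f,\nabla f)]=0$. By the Bochner formula,
\begin{equation*}
\frac12\Delta q^2-\langle\nabla q^2,\nabla f\rangle=|\nabla^2f|^2+\Ric(\nabla f,\nabla f).
\end{equation*}
The functional $\E$ annihilates the left side, by (\ref{ibp}). So (\ref{qe}) gives $\E[|\nabla^2f|^2]=\frac{4\lambda^2}{n-1}$. Using (\ref{qe}) once more,
\begin{equation*}
\E[|\Ric|^2]=\frac{16\lambda^2}{n-1}+\frac{16\lambda^2}{(n-1)^2}=n(n-1)^2 .
\end{equation*}
As $\E[S]=-n(n-1)$, this says that $\E[|\Ric+(n-1)g|^2]=0$.

Finally, (\ref{ibp}) and (\ref{eta}) give $\E[\Delta\eta]=0$ for every $\eta\in C^\infty(N)$. Hence on functions lifted from $N$, the functional $\E$ is the average over $N$. It follows that $\Ric=-(n-1)g$. By X.~Wang's theorem \cite{W}, a closed manifold with $\Ric\geq-(n-1)$ whose universal cover has bottom spectrum $\frac{(n-1)^2}{4}$ is hyperbolic.
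\end{proof}

\section{Topological assumptions in dimension three}\label{Three}

The surfaces used in this section are the warped $\mu$-bubbles of \cite{MW2}, and estimate (\ref{sph}) below is taken from there. We apply it to all boundary components, and we add an argument on the space of ends.

\begin{proof}[Proof of Theorem \ref{A4}]
Suppose that $\lambda=\lambda_1(M)>K$. Then $M$ has infinite volume. As before, take $f$ with $\Delta f=\lambda+q^2$, where $q=|\nabla f|$. Choose $0<b<3$ with $b\lambda>3K$, and put $\psi=bf$. Choose $0<\kappa<1$ so small that $2b>\frac{2-\kappa}{3-2\kappa}\,b^2$.

Let $d\geq0$ be a smooth proper function with $|\nabla d|\leq2$. For large $R$ and $L$, with $R\pm L$ regular values, set
\begin{equation*}
h=\frac{2\pi}{\kappa L}\tan\Big(\frac{\pi(R-d)}{2L}\Big)\quad\text{on }\{|d-R|<L\}.
\end{equation*}
Then $\kappa h^2-2|\nabla h|\geq-\frac{4\pi^2}{\kappa L^2}$. By \cite{CL} and \cite[Section 2]{MW2}, there is a smooth bounded domain containing $\{d\leq R-L\}$, with boundary in $\{|d-R|<L\}$, that minimizes the $\mu$-bubble functional with weight $e^{-\psi}$ and prescribed function $h$. Each boundary component $\Sigma$ has mean curvature $h+\psi_\nu$. The second variation formula with test function $e^{\psi/2}$ gives
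\begin{equation*}
\int_\Sigma\Big(S+2\Delta\psi-\frac12|\nabla_\Sigma\psi|^2-\psi_\nu^2+\frac12(h+\psi_\nu)^2+h^2+2h_\nu\Big)\leq4\pi\chi(\Sigma).
\end{equation*}
Since $(1-\kappa)h^2+\frac12(h+\psi_\nu)^2\geq\frac{1-\kappa}{3-2\kappa}\psi_\nu^2$, the integrand is at least
\begin{equation*}
2b\lambda-6K-\frac{4\pi^2}{\kappa L^2}+\Big(2b-\frac{2-\kappa}{3-2\kappa}\,b^2\Big)q^2 .
\end{equation*}
For $L$ large and fixed, we conclude that
\begin{equation}
\chi(\Sigma)>0\qquad\text{and}\qquad\int_\Sigma q\leq\frac12\int_\Sigma(1+q^2)\leq C_0, \label{sph}
\end{equation}
with $C_0$ independent of $R$ and $\Sigma$.

Keep only the component of the domain that contains a fixed point, fill in the bounded components of its complement, and let $R\to\infty$. We obtain an exhaustion of $M$ by compact connected domains $D_j$ such that every component of $M\setminus D_j$ is unbounded, and every component of $\partial D_j$ satisfies (\ref{sph}).

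Assume (A). Each component $\Sigma$ of $\partial D_j$ is a sphere, so it bounds a compact region. This region lies on the same side of $\Sigma$ as $D_j$, and it contains no component of $M\setminus D_j$. Hence $\partial D_j=\Sigma$, and
\begin{equation*}
\lambda\,\mathrm{Vol}(D_j)\leq\int_{D_j}\Delta f\leq C_0 .
\end{equation*}
This contradicts the fact that $M$ has infinite volume.

Assume (B). We may suppose that the interior of $D_1$ carries $H_1(M,\R)$. Then each component of $M\setminus D_j$ has connected boundary. Otherwise some loop would cross a component of $\partial D_j$ exactly once, whereas loops in the interior of $D_1$ do not meet it.

Consider the ends all of whose neighborhoods have infinite volume. They form a closed subset $\mathcal Z$ of the compact space of ends, and $\mathcal Z$ is nonempty because $M$ has infinite volume. Being countable and compact, $\mathcal Z$ has an isolated point $e$. Let $E_j$ be the component of $M\setminus D_j$ containing $e$. After discarding finitely many $D_j$, we may assume that $E_1$ contains no other point of $\mathcal Z$. By compactness of its set of ends, $E_1\setminus E_j$ then has finite volume.

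Let $0\leq\eta\leq1$ be a cut-off function. Multiply $\Delta f=\lambda+q^2$ by $\eta^2$ and integrate over $E_1\setminus E_j$, whose boundary has two components. By (\ref{sph}),
\begin{equation*}
\lambda\int_{E_1\setminus E_j}\eta^2\leq2C_0+\int_{E_1\setminus E_j}|\nabla\eta|^2 .
\end{equation*}
Letting $\eta\to1$ with $\sup|\nabla\eta|\to0$, and then $j\to\infty$, we get $\lambda\,\mathrm{Vol}(E_1)\leq2C_0$. This contradicts $e\in\mathcal Z$.
\end{proof}

Neither condition in (B) can be omitted. The three-dimensional manifold in Example \ref{E1} has $b_1=0$ and a Cantor set of ends. For an example with one end, give the connected sum of four copies of $\mathbb S^2\times\mathbb S^1$ a metric with $S>0$, and take a normal cover whose deck group is the fundamental group of a surface of genus two. This group is nonamenable, so the cover has $\lambda_1>0$ by Brooks \cite{B}.

\end{document}
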